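\documentclass[final, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[A threshold manifold for the planar cubic NLS]{A Threshold Manifold for Pseudoconformal Blow-up\\ of the Focussing Cubic NLS in $\mathbb R^{1+2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\nn}{\mathfrak n}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
The focussing cubic Schr\"odinger equation in the plane,
\begin{equation}\label{NLS}
iu_t+\Delta u=-|u|^2u,
\end{equation}
has the explicit solution $S(t,x)=|t|^{-1}e^{i|x|^2/4t-i/t}Q(x/t)$, where $Q$ is the ground state. It blows up at $t=0$ at the pseudoconformal rate $\|\nabla S(t)\|_2\sim|t|^{-1}$. The data that lead to this rate have been conjectured to form a manifold of codimension one.

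We prove this in an $H^2$ neighbourhood of $S(t_0)$, $t_0<0$, without symmetry or decay conditions. The manifold is of class $C^1$. Solutions scatter on one side of it and blow up at the log-log rate on the other. Our only hypothesis is the spectral property of Merle and Rapha\"el, which was verified numerically by Fibich, Merle, and Rapha\"el.

The proof starts from Beceanu's use of $L^2$ in time estimates for the nonselfadjoint linearization within the modulation method. To this we add a monotonicity formula and a logarithmic gain in local decay, both particular to two dimensions.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Let $Q>0$ be the radial decaying solution of $-\Delta Q+Q=Q^3$ in $\R^2$. Parameters $\lambda>0$, $\gamma,b\in\R$, $\xi,\beta\in\R^2$ determine the unitary map
\begin{equation}\label{G}
(Gh)(x)=\lambda^{-1}e^{i\gamma+i\phi(y)}h(y),\qquad y=\frac{x-\xi}{\lambda},\qquad \phi(y)=\beta\cdot y-\frac b4|y|^2 .
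\end{equation}
For $t<0$ one has $S(t)=GQ$ with $\lambda=b=|t|$, $\gamma=1/|t|$, $\xi=\beta=0$.

\begin{theorem}[Main result]\label{main}
Impose Assumption \ref{SP} below and let $t_0<0$. There are an open set $\mc U\subset H^2(\R^2)$ and a $C^1$ submanifold $\mc N\subset\mc U$ of real codimension one, containing $S(t_0)$, such that $\mc U\setminus\mc N$ has two components $\mc U_\pm$ and solutions of \eqref{NLS} behave as follows for $t\ge t_0$.
\begin{enumerate}
\item If $u(t_0)\in\mc N$, then $u$ blows up at a time $T<\infty$ and $(T-t)\|\nabla u(t)\|_2$ has a finite positive limit. More precisely, there are parameters for which $u(t)-G(t)Q$ is bounded in $H^1$ and converges in $L^2$ as $t\to T$, while $\xi(t)$ converges, $\lambda(t)/(T-t)\to\ell\in(0,\infty)$, and $|b|+|\beta|\les\lambda$.
\item If $u(t_0)\in\mc U_-$, then $u$ exists for all $t\geq t_0$ and scatters in $H^2$.
\item If $u(t_0)\in\mc U_+$, then $u$ blows up at a time $T<\infty$ and, as $t\to T$,
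\begin{equation}\label{loglog}
\|\nabla u(t)\|_2\sim\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{theorem}

Thus $\mc N$ is exactly the set of data in $\mc U$ that blow up at the pseudoconformal rate. In particular it is invariant under the flow, relative to $\mc U$.

\subsection{Background}
Equation \eqref{NLS} models the self-focussing of a light beam in a Kerr medium. It conserves the mass $\|u\|_2^2$ and the energy $E(u)=\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4$, and its scaling preserves the mass. The flow is smooth on $H^2$, and an $H^2$ solution continues as long as its $H^1$ norm stays bounded \cite{caz}. Merle \cite{merle} proved that $S$ is, up to symmetries, the only $H^1$ solution of mass $\|Q\|_2^2$ that blows up in finite time.

\subsection{The theory of Merle and Rapha\"el}
Let $\Lambda=1+y\cdot\nabla$. The analysis of blow-up slightly above the minimal mass rests on the following \emph{spectral property}, introduced in \cite{mr1}.

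\begin{assumption}\label{SP}
There is $c>0$ such that
\[
\|\nabla k_1\|_2^2+\|\nabla k_2\|_2^2+\int Q\,(y\cdot\nabla Q)(3k_1^2+k_2^2)\ge c\big(\|\nabla k_1\|_2^2+\|\nabla k_2\|_2^2\big)
\]
for all real $k_1,k_2\in H^1(\R^2)$ with $k_1\perp Q,\Lambda Q,yQ$ and $k_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$.
\end{assumption}

Fibich, Merle, Rapha\"el \cite{fmr} established this with the help of a numerical computation, which is why we display it as a hypothesis. It yields the following dichotomy, due to Rapha\"el \cite{rap} and Merle, Rapha\"el \cite{mr2}.

\begin{theorem}\label{dich}
Under Assumption \ref{SP} there is $\alpha^*>0$ with the following property. If an $H^1$ solution with $\|Q\|_2<\|u\|_2<\|Q\|_2+\alpha^*$ blows up at $T<\infty$, then either \eqref{loglog} holds or $\liminf_{t\to T}(T-t)\|\nabla u(t)\|_2>0$.
\end{theorem}

\subsection{Known results on pseudoconformal blow-up}
Bourgain, Wang \cite{bw} constructed solutions of the form $S(t)+z(t)+o(1)$ in dimensions one and two, where $z$ is smooth and very flat at the singularity. Martel, Naumkin \cite{mn} obtained nonflat profiles on the line. Merle, Rapha\"el, Szeftel \cite{mrs} found, through each small radial Bourgain--Wang solution of \eqref{NLS}, a curve of data that passes from scattering to log-log blow-up. The constructions of \cite{bw} and \cite{mrs} run backward from the singular time, so they do not describe a full neighbourhood of the data.

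The codimension-one conjecture is attributed to Perelman in \cite[Conjecture 1.2]{ks} and is recorded for \eqref{NLS} in \cite[\S1.2]{mrs}. The closest earlier result is that of Krieger, Schlag \cite{ks}, who proved a version of it in the measurable category for the quintic equation on the line. They identify the unbounded drift between the phases of two solutions as the obstacle to continuity. For the planar equation we know of no earlier construction of a codimension-one set of such data, of any regularity. For other critical models, threshold or blow-up manifolds were obtained by Martel, Merle, Nakanishi, Rapha\"el \cite{mmnr} (gKdV) and by Kim, Kwon \cite{kk} (equivariant Chern--Simons--Schr\"odinger).

\subsection{The result of Beceanu}
Beceanu \cite{bec} constructed a centre-stable manifold for the cubic equation in $\R^3$, in a space preserved by the flow. We borrow the plan of that proof. An $L^2$ in time estimate for the nonselfadjoint linearized evolution absorbs the small localized linear terms created by modulation. Decay measured in $L^2_t$ offsets the polynomial growth caused by the generalized kernel. Differences of solutions are measured in a weaker norm, which is allowed to grow.

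\subsection{Current paper}
In our problem there is no unstable eigenvalue. The instability lies in a Jordan block of length four: changing the mass of the core by $\eta$ shifts its phase by about $\eta\lambda^{-3}$. Moreover, in the plane the radiation seen by the core has size $\lambda$, up to logarithms. This is also the size of $b$, so the radiation enters the law of collapse without any power gain. Three arguments deal with this.

First, near the core the radiation is close to a logarithmically growing solution of the zero energy equation. A Pohozaev identity shows that it then gives up energy to a shrinking core (Propositions \ref{zero} and \ref{collapse}).

Second, we compare two solutions after rotating the core but not the radiation (Lemma \ref{var}). Applied to $\partial_tu$, this comparison shows that the radiation is nearly monochromatic at the core. The terms produced by the phase drift then become total derivatives (Proposition \ref{cone}). This step uses $H^2$ data, and we do not know whether Theorem \ref{main} holds in $H^1$.

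Third, when the core rebounds, the energy transfer has the wrong sign. We control it by a logarithmic gain in local decay (Lemma \ref{log}) and Hardy's inequality.

The decomposition of the solution and the formal law for its parameters go back to \cite{per,mr1,ks,mrs}. The invariant cone argument is in the spirit of Bates, Jones \cite{bj}.

\subsection{Linear estimates}\label{notation}
We regard $L^2$ as a real space, with $\la g,h\ra=\mathrm{Re}\int g\bar h$. Operators are real-linear. Let $f(u)=|u|^2u$ and
\[
Vh=f'(Q)h=2Q^2h+Q^2\bar h,\qquad L=-\Delta+1-V,\qquad \mc L=-iL .
\]
The operator $L$ acts on real and imaginary parts as $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. The maps \eqref{G} form a group with the seven skew-symmetric generators
\[
A_\gamma=i,\quad A_\lambda=\Lambda,\quad A_\xi=\nabla,\quad A_\beta=iy,\quad A_b=i|y|^2/4 .
\]
We write $m\cdot A=\sum m_jA_j$. Let $\rho$ be the radial Schwartz solution of $L_+\rho=|y|^2Q/4$. Then $\mc L\rho=-A_bQ$, and $L_+\Lambda Q=-2Q$ gives $c_0:=\la\rho,Q\ra=\frac18\|yQ\|_2^2$.

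We use the following facts from Weinstein \cite{wein} and Kwong \cite{kwong}. The generalized kernel of $\mc L$ has the basis $A_jQ,\rho$, and the form $\la g,ih\ra$ is nondegenerate on it. Let $P_0$ be the projection onto it that is orthogonal for this form, and let $P_c=1-P_0$. Then
\begin{equation}\label{weinstein}
\la Lh,h\ra\sim\|h\|_{H^1}^2\qquad\text{for }h\in P_cH^1 .
\end{equation}

Let $X_\pm$ have the norms $|h|_\pm=\|\la y\ra^{\pm4}h\|_2$, and put $\|h\|_E=\|\nabla h\|_2+|h|_-$. An operator is \emph{localizing} if it and its adjoint map $\la y\ra^NL^2$ boundedly into $\la y\ra^{-N}H^1$ for every $N$. If $T$ is localizing, then $T$, $A_jT$, and $TA_j$ are bounded from $X_-$ to $X_+$.

The next three statements are proved in Section \ref{linear}, under Assumption \ref{SP}.

\begin{proposition}\label{J}
There is a symmetric localizing operator $\mc K$ such that $\mc J=i(1+\mc K)$ commutes with $\mc L$ and satisfies $\mc J=P_c\mc JP_c$, $\mc J^2=-P_c$. Both $\mc L$ and $\mc J$ are skew-symmetric for the form
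\[
\mc M(g,h)=\la(1+\mc K)g,h\ra,
\]
and $\mc M(h):=\mc M(h,h)\sim\|P_ch\|_2^2$.
\end{proposition}

The observation that $\mc J-i$ is localizing, and its use in removing a time-dependent phase, are due to Buslaev, Perelman \cite{bp}. Set $\mc V=V+\mc K$, so that $\mc L+\mc J=i(\Delta+\mc V)$, and
\[
\mc F=L^2_tX_++L^1_tL^2_x+L^{3/2}_tL^{6/5}_x .
\]

\begin{proposition}\label{str}
If $\psi\in C([t_1,t_2];L^2)$ solves $\psi_t=i(\Delta+\mc V)\psi+F$, then
\[
\|P_c\psi\|_{L^2_tX_-}\les\|\psi(t_1)\|_2+\|F\|_{\mc F},
\]
with a constant independent of the interval.
\end{proposition}

\begin{proposition}\label{zero}
For $h\in H^1$,
\begin{equation}\label{coer}
\mc E(h):=\|\nabla h\|_2^2-\la\mc Vh,h\ra\ge c\|h\|_E^2-C|P_0h|_-^2 .
\end{equation}
The quadratic forms $\mc H_1(h)=-\la\mc Vh,y\cdot\nabla h\ra$ and $\mc H_2(h)=\la\mc Kh,\Lambda h\ra$ are bounded on $X_-$. If $P_0h=0$, then $\mc H_2(\mc Jh)=-\mc H_2(h)$. For $h\in H^2$,
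\begin{equation}\label{flux}
\mc H_1(h)\ge c|h|_-^2-C\|h\|_E\|(\Delta+\mc V)h\|_2-C|P_0h|_-^2 .
\end{equation}
\end{proposition}

\section{Proof of the Nonlinear Results}
We fix small absolute constants $\delta_*$ and $\kappa$, then a large constant $M$, and then small constants $\theta$, $\lambda_0$, $\delta$, each depending on the previous ones. Implicit constants do not depend on $M,\theta,\lambda_0,\delta$ unless this is indicated.

\subsection{Formulation of the problem}
By the implicit function theorem, a function $u$ that is $L^2$-close to the orbit of $Q$ can be written as
\begin{equation}\label{dec}
u=G(Q+v),\qquad v=a\rho+\e,\qquad a\in\R,\quad P_0\e=0 .
\end{equation}
The parameters are locally unique and depend smoothly on $u\in L^2$. Along a solution we continue them in time. Put
\[
R=G\e,\qquad\tilde\e=e^{i\phi}\e,\qquad q=|a|+\|\tilde\e\|_E,\qquad q_2=q+\|\Delta\tilde\e\|_2 ,
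\]
so that $\|\nabla R\|_2\le q/\lambda$. Throughout we assume, and in each continuity argument we verify, that $|b|+|\beta|+q+\|v\|_2\le\delta_*$. The Hardy, Sobolev, and Gagliardo--Nirenberg inequalities give, for $2\le p<\infty$,
\begin{equation}\label{sob}
\begin{gathered}
\|\la y\ra^{-2}\e\|_p+|A_j\e|_-\les_p q,\qquad|\tilde\e-\e|_-\les(|b|+|\beta|)q,\qquad\|\e\|_6^3\les q^2,\\
\|\la y\ra^{-2}\e\|_\infty\les q_2,\qquad\|\e\|_\infty^2\les\|\e\|_4^{4/3}\|\Delta\tilde\e\|_2^{2/3}\les q_2^{4/3}.
\end{gathered}
\end{equation}

If a dot denotes any derivative of the parameters, then $G^{-1}\dot G=i\dot\gamma+\omega\cdot A$, where
\begin{equation}\label{omega}
\begin{gathered}
\omega_\gamma=-\beta\cdot\dot\xi/\lambda,\qquad\omega_\lambda=-\dot\lambda/\lambda,\qquad\omega_\xi=-\dot\xi/\lambda,\\
\omega_\beta=\dot\beta-\beta\dot\lambda/\lambda+b\dot\xi/2\lambda,\qquad\omega_b=-\dot b+2b\dot\lambda/\lambda .
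\end{gathered}
\end{equation}
Also $\lambda^2G^{-1}\Delta G=(\nabla+i\nabla\phi)^2$. In the time variable $ds=dt/\lambda^2$ it follows that
\begin{equation}\label{T}
\lambda^2G^{-1}(\partial_t-i\Delta)G=\mc T+iV,\qquad\mc T=\partial_s-\mc L+m\cdot A,
\end{equation}
where the coefficients $m_j$ are defined by
\begin{equation}\label{ms}
\begin{gathered}
\lambda_s/\lambda=-b-m_\lambda,\qquad\xi_s/\lambda=2\beta-m_\xi,\qquad\gamma_s=1+|\beta|^2+m_\gamma-\beta\cdot m_\xi,\\
b_s=-b^2-2bm_\lambda-m_b,\qquad\beta_s=-b\beta+m_\beta-\beta m_\lambda+\tfrac b2m_\xi .
\end{gathered}
\end{equation}
If $Gh\in C_tH^1\cap C^1_tH^{-1}$, we may differentiate $\mc M(h)=\|Gh\|_2^2+\la\mc Kh,h\ra$. By Proposition \ref{J} the result is
\begin{equation}\label{dM}
\tfrac12\partial_s\mc M(h)=\mc M(h,\mc Th)+\la m\cdot A\,\mc Kh,h\ra .
\end{equation}

We measure the excess mass of the core by the number $\alpha$, where
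\begin{equation}\label{alpha}
2c_0\alpha:=\|u\|_2^2-\|Q\|_2^2-\mc M(v)=2c_0a-\la\mc Kv,v\ra .
\end{equation}
The second equality uses $\la\e,Q\ra=0$. Note that $\|v\|_2^2\sim\mc M(v)+\alpha^2$. Finally, let $\mu_b=m_b+a$ and $\mu_j=m_j$ for $j\ne b$.

\begin{lemma}\label{mod}
Each of $\mu_j$, $a_s$, $a-\alpha$ is a function $\Phi(v)$. Moreover $\alpha_s=\Psi(v)$ and $\mc T\e=if(\e)+F(v)$. These functions satisfy
\begin{gather*}
|\Phi|\les|v|_-^2,\qquad|d\Phi(v)h|\les q|h|_-,\qquad|\Psi|\les q|v|_-^2,\qquad|d\Psi(v)h|\les q^2|h|_-,\\
|F|_+\les q^2,\qquad|A_jF|_+\les q_2^2,\qquad|dF(v)h|_+\les q_2|h|_- .
\end{gather*}
In addition,
\begin{equation}\label{force}
2c_0(a-\alpha-\mu_b)=\mc H_1(\e)+\mc H_2(\e)+O(|a|q+q^3).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{T}, equation \eqref{NLS} becomes $\mc Tv=iN(v)-m\cdot AQ$, with $N(v)=Q(2|v|^2+v^2)+f(v)$. Apply $P_0$ to get
\begin{equation}\label{root}
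\mu\cdot AQ+a_s\rho=P_0\big(iN(v)-m\cdot Av\big).
\end{equation}
Here $a$ is a bounded linear function of $v\in X_-$. So \eqref{root} is a linear system for $(\mu,a_s)$ with matrix $1+O(|v|_-)$, and it determines them as functions of $v$. Subtracting $\mc T(a\rho)$ from the equation gives
\[
F=i\big(N(v)-f(\e)\big)-a\,m\cdot A\rho-\mu\cdot AQ-a_s\rho .
\]
Mass conservation, \eqref{dM}, and $\mc M(v,A_jQ)=\la v,if(v)\ra=0$ give
\[
-c_0\Psi=\la v,iQ(2|v|^2+v^2)\ra+\la\mc Kv,iN(v)\ra+\la m\cdot A\,\mc Kv,v\ra .
\]
Every term in these formulas contains a Schwartz factor or the operator $\mc K$. The bounds therefore follow from H\"older's inequality, \eqref{sob}, and $\|h\|_3^3\les\|h\|_2^2\|\nabla h\|_2$.

For \eqref{force}, pair \eqref{root} with $i\Lambda Q$. On the left only $\la A_bQ,i\Lambda Q\ra=-2c_0$ survives. Writing $\e=\e_1+i\e_2$, we obtain
\[
-2c_0\mu_b=\int Q\Lambda Q\,(3\e_1^2+\e_2^2)+O(|a|q+q^3).
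\]
The integral equals $-\la V\e,y\cdot\nabla\e\ra$. Add $2c_0(a-\alpha)=\la\mc K\e,\e\ra+O(|a|q)$ and use $1=\Lambda-y\cdot\nabla$.
\end{proof}

In the original variables the equation for $\e$ reads
\begin{equation}\label{R}
R_t=i\Delta R+if(R)+\lambda^{-2}G(iV\e+F).
\end{equation}
The last term has $L^1$ norm $O(q/\lambda)$.

\begin{lemma}\label{energy}
Let $\mc D=\lambda^2E(u)-c_0(b^2-\alpha)-c_1|\beta|^2$, where $c_1=\frac12\|Q\|_2^2$, and let $\varpi=b^2+|\beta|^2+|\alpha|$. Then
\[
cq^2-C\varpi^2\le\mc D\le C(q^2+\varpi^2).
\]
\end{lemma}
\begin{proof}
We expand $\lambda^2E(u)=E(e^{i\phi}(Q+a\rho)+\tilde\e)$ and use $a=\alpha+O(q^2)$. Since $E(Q)=0$ and $E'(Q)=-Q$, the part independent of $\e$ is $c_0(b^2-a)+c_1|\beta|^2+O(\varpi^2+q^4)$. The linear part is
\[
\la-Q-2i\beta\cdot\nabla Q+ib\Lambda Q,\e\ra+O(\varpi q+q^3),
\]
and the pairing vanishes because $P_0\e=0$. The rest is $\frac12(\|\nabla\tilde\e\|_2^2-\la V\e,\e\ra)+O(\delta_*q^2)$. Now substitute \eqref{alpha} for $a$ and replace $\e$ by $\tilde\e$ in the localized terms. This gives
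\[
\mc D=\tfrac12\mc E(\tilde\e)+O(\varpi^2+\varpi q+\delta_*q^2).
\]
Since $|P_0\tilde\e|_-\les\delta_*q$, the claim follows from \eqref{coer}.
\end{proof}

\subsection{Estimates along a moving soliton}
\begin{definition}
An interval $I=[s_1,s_2]$ is a \emph{window of rate $\nu$} if $\nu\le\kappa$, $|I|\le\kappa/\nu$, and $|b|+|\beta|+q\le\nu$ on $I$.
\end{definition}

In the next two proofs we rescale and translate so that $\lambda(s_1)=1$ and $\xi(s_1)=0$. By \eqref{ms}, $|\lambda-1|+|\xi|+|\gamma_s-1|+|m|\les\kappa$ on $I$.

\begin{lemma}\label{window}
For small $\kappa$, on every window and for $h\in C(I;L^2)$,
\[
\|h\|_{L^2_sX_-}\les\|h(s_1)\|_2+\|\mc Th\|_{\mc F}+\|P_0h\|_{L^2_sX_-}.
\]
\end{lemma}
\begin{proof}
Let $\Theta=\cos\gamma+\sin\gamma\,\mc J=e^{i\gamma}+\sin\gamma\;i\mc K$ and $k=\Theta h$. The operator $\Theta$ commutes with $\mc L$ and is bounded on $X_\pm$, $L^2$, and $L^{6/5}$. One has $|h|_-\les|k|_-+|P_0h|_-$ and
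\[
\mc Tk=\Theta\mc Th+\gamma_s(\mc Jk-\sin\gamma\,P_0h)+\sin\gamma\,[m\cdot A,i\mc K]h .
\]
Put $G_0=e^{-i\gamma}G$ and $\psi=G_0k$. By \eqref{T}, $\lambda^2G_0^{-1}(\partial_t-i\Delta)G_0=\mc T+iV-i\gamma_s$. Hence
\[
(\partial_t-i\Delta)\psi=\lambda^{-2}G_0\big(i(V+\gamma_s\mc K)G_0^{-1}\psi+\Theta\mc Th\big)+O_{X_+}(\kappa|h|_-+|P_0h|_-).
\]
The potential no longer contains the phase. The parameters of $G_0$ are within $O(\kappa)$ of those of the identity, and $[A_j,V]$, $[A_j,\mc K]$ map $X_-$ to $X_+$. Integrating these commutators along a path of parameters, we see that the potential differs from $i\mc V$ by $O(\kappa)$ as a map from $X_-$ to $X_+$. In the same way $|P_0\psi|_-\les|P_0h|_-+\kappa|h|_-$. Proposition \ref{str} now gives the asserted bound with the extra term $C\kappa\|h\|_{L^2_sX_-}$, which we absorb.
\end{proof}

Fix $\varphi\in C_c^\infty$ with $\int\varphi=1$ and define the averages
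\[
[R]_{x,r}=r^{-2}\int\varphi\big((x'-x)/r\big)R(x')\,dx' .
\]
By Poincar\'e's inequality they change by $O(\|\nabla R\|_2)$ when $x$ moves by $O(r)$ or $r$ changes by a bounded factor. If $R_k$ are the Littlewood--Paley pieces of $R$, then $|[R]_{x,2^{-n-1}}-[R]_{x,2^{-n}}|\les\sum_k2^{-|k-n|}\|\nabla R_k\|_2$. Therefore
\begin{equation}\label{avg}
\sum_{n\in\mathbb Z}\big|[R]_{x,2^{-n-1}}-[R]_{x,2^{-n}}\big|^2\les\|\nabla R\|_2^2 .
\end{equation}

\begin{lemma}\label{log}
On a window of rate $\nu$, with $r=\nu^{-1/2}$,
\[
\|\e\|_{L^2_sX_-}\les\frac r{\log r}\Big(\lambda\big|[R]_{\xi,\lambda r}\big|(s_1)+\sup_Iq\Big)\les\frac r{\sqrt{\log r}}\sup_Iq .
\]
\end{lemma}
\begin{proof}
The second inequality follows from \eqref{avg} and $\lambda|[R]_{\xi,\lambda}|\les q$. To prove the first, denote the large bracket by $p$. Let $\psi$ be the free wave that equals $R$ at $s_1$. The window lasts for a time $O(r^2)$.

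The free Strichartz estimate gives $\|\nabla\psi\|_{L^3_tL^6_x\cap L^\infty_tL^2_x}\les p$. Also $|\partial_t[\psi]_{0,r}|\les r^{-2}p$, so $|[\psi]_{0,r}|\les p$. By Morrey's inequality, $|\psi(t,x)|\les p+(r+|x|)^{2/3}\|\nabla\psi(t)\|_6$, and hence
\begin{equation}\label{free}
\|\la x/r\ra^{-1}\psi\|_{L^2_tL^\infty_x}\les rp .
\end{equation}

We cut a hole in $\psi$ with the usual capacity function. Let $l$ be smooth and equal to $\log|x|$ for $|x|\ge1$. Let $\vartheta\in C_c^\infty(\{|x|<2\})$ equal $1$ for $|x|\le1$, and set $\chi=1-\vartheta(x/r)(1-l(x)/\log r)$. Then
\begin{gather*}
|\chi|\les\frac{\log(2+|x|)}{\log r},\qquad|\nabla\chi|\les\frac{1_{|x|\le2r}}{\la x\ra\log r},\\
|\Delta\chi|\les\frac{1_{|x|\le1}+r^{-2}1_{|x|\le2r}}{\log r},\qquad\|1-\chi\|_4\les\frac{r^{1/2}}{\log r}.
\end{gather*}
Apply Lemma \ref{window} to $h=\e-G^{-1}(\chi\psi)$, for which
\[
\mc Th=if(\e)+F+iVG^{-1}(\chi\psi)+i\lambda^2G^{-1}(\psi\Delta\chi+2\nabla\chi\cdot\nabla\psi).
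\]
Each of the following quantities is $O(rp/\log r)$.
\begin{itemize}
\item $\|h(s_1)\|_2$, because $\|R(s_1)\|_{L^4(|x|\le2r)}\les r^{1/2}p$.
\item $\|\chi\psi\|_{L^2X_-}$, by \eqref{free}. This controls $h-\e$, $P_0h$, and the term with $V$.
\item $\|\psi\Delta\chi\|_{L^2X_++L^1L^2}$, again by \eqref{free}.
\item $\|\nabla\chi\cdot\nabla\psi\|_{L^{3/2}L^{6/5}}$, because $\|\nabla\chi\|_{L^3L^{3/2}}\les r/\log r$.
\item $\|f(\e)\|_{L^1L^2}+\|F\|_{L^2X_+}$, which is $O(\nu^{-1}\sup q^2)=O(p)$.\qedhere
\end{itemize}
\end{proof}

\subsection{The linearized flow}
Introduce
\[
B=b/\lambda,\quad W=\beta/\lambda,\quad Y=\alpha/\lambda^2,\quad Z=\mc D/\lambda^2=E(u)-c_0(B^2-Y)-c_1|W|^2 .
\]
Equations \eqref{ms} take the form
\begin{equation}\label{mt}
\begin{gathered}
\lambda_t=-B-\frac{m_\lambda}\lambda,\qquad\xi_t=2W-\frac{m_\xi}\lambda,\qquad\gamma_t=\frac{1+m_\gamma-\beta\cdot m_\xi}{\lambda^2}+|W|^2,\\
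B_t=\frac{a-\mu_b-bm_\lambda}{\lambda^3},\qquad W_t=\frac{m_\beta+\frac b2m_\xi}{\lambda^3},\qquad\alpha_t=\frac{\Psi}{\lambda^2}.
\end{gathered}
\end{equation}
A prime denotes the derivative in the time $d\sigma=\lambda\,ds=dt/\lambda$. Let $\zeta=|v|_-^2/\lambda^2$. As long as $B$, $W$, $Y$, and $q/\lambda$ are bounded, Lemma \ref{mod} gives
\begin{equation}\label{ode}
\begin{gathered}
(\log\lambda)'=-B+O(\lambda\zeta),\qquad B'=Y+O(\zeta),\qquad|\alpha'|\les q\lambda\zeta,\\
|(B^2-Y)'|+|W'|+|Z'|\les\zeta .
\end{gathered}
\end{equation}

We say that the solution is \emph{collapsing} on an interval if
\begin{equation}\label{C}
|B-1|+|W|+|Y|\le3\theta,\qquad q_2\le\theta\lambda,\qquad\lambda\le\theta^3
\end{equation}
there. In this case $|a|\les\theta\lambda^2$ and $(\log\lambda)'=-1+O(\theta)$. A subinterval of $\sigma$-length at most $\kappa_1=\kappa/10$ will be called a \emph{step}. A step is a window of rate $2\lambda(s_1)$, and all values of $\lambda$ on it are comparable.

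Let $\dot u\in C_tL^2$ solve the linearized equation $\partial_t\dot u=i(\Delta+f'(u))\dot u$. A dot now denotes the induced variation of each quantity at fixed $t$. With $\omega$ as in \eqref{omega}, define
\begin{equation}\label{D}
D=G^{-1}\dot R+\dot\gamma\,i\mc K\e=\dot\e+\dot\gamma\mc J\e+\omega\cdot A\e\in L^2
\end{equation}
and
\[
z=(z_1,\dots,z_5)=(\lambda^3\dot\gamma,\ \lambda\dot\lambda,\ \lambda^2\dot B,\ \lambda\dot\xi,\ \lambda^2\dot W)\in\R^7 .
\]
The linear map
\[
\mc Bz=(-3z_1-2z_2,\ -z_2-z_3,\ -2z_3,\ -z_4+2z_5,\ -2z_5)
\]
has eigenvalues $-1,-2,-3$. Fix a norm $|\cdot|_*$ on $\R^7$ with $|e^{\sigma\mc B}z|_*\le e^{-\sigma/2}|z|_*$ for $\sigma\ge0$, and put
\[
\nn=|z|_*+\lambda^{3/2}\mc M(D)^{1/2}.
\]

\begin{lemma}\label{var}
Let $I$ be a step and $\eta=\sup_I(\nn+|\dot\alpha|)$. Then on $I$
\begin{gather}
|\omega|+|\dot v|_-+|\partial_s\dot\gamma|\les\lambda^{-2}\eta,\label{v1}\\
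\|\dot v+\dot\gamma\mc J\e\|_{L^2_sX_-}\les\lambda^{-3/2}\eta,\label{v2}\\
|\mc M(D(s))-\mc M(D(s_1))|\les\theta\lambda^{-3}\eta^2.\label{v3}
\end{gather}
\end{lemma}
\begin{proof}
All these quantities depend continuously on $\dot u(s_1)\in L^2$. We may therefore assume that $\dot u$ is the derivative of a smooth family of $H^2$ solutions.

The bound for $\omega$ follows from \eqref{omega}. Since $P_0D=P_0(\omega\cdot A\e)$, we get $|P_0D|_-\les\lambda^{-1}\eta$ and $\|D\|_2\les\lambda^{-3/2}\eta$. Next,
\begin{equation}\label{vhat}
\dot v+\dot\gamma\mc J\e=\dot a\rho+D-\omega\cdot A\e,\qquad|\dot a|\le|\dot\alpha|+Cq|\dot v|_- .
\end{equation}
Hence $|\dot v|_-\les\lambda^{-2}\eta$ and $|\dot a|\les\lambda^{-1}\eta$. Varying the equation for $\gamma_t$ in \eqref{mt} completes the proof of \eqref{v1}.

Now vary \eqref{R}. The function $h=G^{-1}\dot R=\dot\e+(i\dot\gamma+\omega\cdot A)\e$ satisfies
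\begin{multline*}
\mc Th=if'(\e)h+\dot\gamma[i,iV]\e+[\omega\cdot A,iV]\e+2\omega_\lambda iV\e\\
+(2\omega_\lambda+i\dot\gamma+\omega\cdot A)F+dF(v)\dot v .
\end{multline*}
The term $\dot\gamma[i,iV]\e$ is too large by a factor $\lambda^{-1}$. However,
\[
\mc T(\dot\gamma\,i\mc K\e)=(\partial_s\dot\gamma)i\mc K\e+\dot\gamma\big(i\mc K\mc T\e-[\mc L,i\mc K]\e+[m\cdot A,i\mc K]\e\big),
\]
and $[\mc L,\mc J]=0$ means that $[\mc L,i\mc K]=[i,iV]$. So this term cancels in the sum, and
\[
\mc TD=if'(\e)D+F^\sharp,\qquad|F^\sharp|_+\les q_2\big(|\omega|+|\partial_s\dot\gamma|+|\dot v|_-\big)+q_2^2|\dot\gamma|\les\theta\lambda^{-1}\eta .
\]
Thus $\|F^\sharp\|_{L^2X_+}\les\theta\lambda^{-3/2}\eta$. By \eqref{sob}, $\int_I\|\e\|_\infty^2\,ds\les\lambda^{1/3}\le\theta$. Lemma \ref{window} gives $\|D\|_{L^2X_-}\les\lambda^{-3/2}\eta$, and \eqref{v2} follows from \eqref{vhat}. Finally, \eqref{dM} gives
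\[
|\partial_s\mc M(D)|\les\|\e\|_\infty^2\|D\|_2^2+|D|_-|F^\sharp|_++q|D|_-^2,
\]
which integrates to \eqref{v3}.
\end{proof}

\subsection{Stability}
The flow is a local diffeomorphism of $H^2$, so it suffices to prove Theorem \ref{main} for $t_0=-\lambda_0$. Write $S(t_0)=G_*Q$ and let $e_*=G_*\rho$. We consider the box of data
\begin{equation}\label{box}
u(t_0)=S(t_0)+w+he_*,\qquad\la w,S(t_0)\ra=0,\quad\|w\|_{H^2}<\delta,\quad h\in[-\delta,\delta].
\end{equation}
Its interior will be $\mc U$. At the initial time, where we set $\sigma=0$, one has $\|v\|_2\les\delta$ and $\alpha=h+O(\delta^2)$. By \eqref{alpha}, at all later times
\begin{equation}\label{mass}
|2c_0\alpha+\mc M(v)|\les\delta,\qquad\|v\|_2^2\les\delta+|\alpha| .
\end{equation}

\begin{proposition}\label{collapse}
For data \eqref{box} there is a time $t_e<\infty$ such that on $[t_0,t_e)$ the solution is collapsing, $|Y|<\theta$, and
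\begin{equation}\label{apriori}
\frac{q_2^2}{\lambda^2}+|B^2-Y-1|+|W|+\int_0^\sigma\zeta\les\lambda_0^{1/2}.
\end{equation}
On each step in $[t_0,t_e)$,
\begin{equation}\label{mono}
\|v_s+\mc J\e\|_{L^2_sX_-}\les\lambda^{3/2}.
\end{equation}
As $t\to t_e$, either $\lambda\to0$, or the solution continues and $|Y(t_e)|=\theta$.
\end{proposition}
\begin{proof}
Let $[t_0,t_e)$ be the maximal interval on which \eqref{C} holds, $\|v\|_2\le\delta_*$, and $|Y|<\theta$. It is bounded, because $dt=\lambda\,d\sigma$ and $\lambda$ decays exponentially in $\sigma$.

We first apply Lemma \ref{var} to $\dot u=\partial_tu\in C_tL^2$. For this choice \eqref{mt} gives $|z|_*+|\dot\alpha|\les\lambda$. By \eqref{v3}, on each step
\[
\sup_I\mc M(D)\le(1+C\theta)\mc M(D(s_1))+C\theta\lambda^{-1}.
\]
Over a full step $\lambda$ is multiplied by at most $e^{-\kappa_1/2}$, and $D(t_0)\to0$ as $\delta\to0$. For small $\theta$ it follows that $\lambda\mc M(D)\les1$, so $\eta\les\lambda$. Now \eqref{v2} and $\gamma_s=1+O(\lambda^2)$ give \eqref{mono}. Furthermore, by \eqref{R} and \eqref{D},
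\[
\lambda^2D=ie^{-i\phi}\Delta\tilde\e+i(V+\gamma_s\mc K)\e+if(\e)+F .
\]
Since $\|D\|_2\les\lambda^{-1/2}$, we conclude with the help of \eqref{sob} that
\begin{equation}\label{elliptic}
\|(\Delta+\mc V)\tilde\e\|_2\les\lambda^{3/2}.
\end{equation}

Next we show that $Z$ almost decreases. By \eqref{mt},
\[
(B^2-Y)'=2B\lambda^{-2}(a-\alpha-\mu_b)+O(\theta\zeta),\qquad(|W|^2)'=O(\theta\zeta).
\]
Together with \eqref{force} and $B=1+O(\theta)$, this gives
\[
Z'=-\lambda^{-2}\big(\mc H_1(\e)+\mc H_2(\e)\big)+O(\theta\zeta+\lambda).
\]
Apply \eqref{flux} to $\tilde\e$, using \eqref{elliptic} and $|\tilde\e-\e|_-\les\lambda^2$. We obtain $\lambda^{-2}\mc H_1(\e)\ge c\zeta-C\lambda^{1/2}$.

The form $\mc H_2$ oscillates. Indeed $\e_s=-\mc J\e+P_c(v_s+\mc J\e)$, so the associated symmetric bilinear form satisfies
\[
\partial_s\mc H_2(\e,\mc J\e)=2\mc H_2(\e)+O(q|v_s+\mc J\e|_-).
\]
By \eqref{mono} and an integration by parts, $\int\lambda^{-2}\mc H_2(\e)\,d\sigma=\int\lambda^{-1}\mc H_2(\e)\,ds$ is $O(\lambda)$ on any step. Summing over steps and absorbing $O(\theta\zeta)$, we arrive at
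\[
Z(\sigma)+c\int_0^\sigma\zeta\le Z(0)+C\lambda_0^{1/2}\les\lambda_0^{1/2}.
\]

Lemma \ref{energy} gives $Z\ge cq^2/\lambda^2-C\lambda^2$, and \eqref{elliptic} gives $q_2\les q+\lambda^{3/2}$. Together with \eqref{ode} this proves \eqref{apriori}. In view of \eqref{mass}, all the defining conditions other than $|Y|<\theta$ are strictly improved. If $\lambda$ does not tend to $0$, the $H^1$ norm stays bounded. The solution then continues past $t_e$, and necessarily $|Y(t_e)|=\theta$.
\end{proof}

Let $\mc U_\pm$ be the sets of data with $Y(t_e)=\pm\theta$, and let $\mc N$ be the set of data with $\lambda\to0$. By \eqref{ode}, for $\sigma_1<\sigma_2$ before $t_e$,
\begin{equation}\label{dalpha}
|\alpha(\sigma_2)-\alpha(\sigma_1)|\les\lambda(\sigma_1)^2\int_{\sigma_1}^{\sigma_2}\zeta\les\lambda_0^{1/2}\lambda(\sigma_1)^2 .
\end{equation}
If $\pm Y>\theta/2$ at some time, then $\pm\alpha$ stays bounded below by a positive number, and the data lie in $\mc U_\pm$. Hence $\mc U_\pm$ are relatively open in the box.

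On $\mc N$ we have $\alpha\to0$, so
\begin{equation}\label{onN}
|Y(\sigma)|\les\int_\sigma^\infty\zeta\les\lambda_0^{1/2}.
\end{equation}
Thus $Y\to0$, and by \eqref{ode} $B$ has a limit $\ell$ close to $1$. By \eqref{mt}, $\lambda_t\to-\ell$ and $\xi_t$ is bounded. The function $R$ is bounded in $H^1$. By \eqref{R} it is Lipschitz in time with values in $H^{-2}$, so it converges in $L^2$. Also $\|aG\rho\|_{H^1}\les\lambda$. This proves part (1) of Theorem \ref{main}, with $T=t_e$.

We also need the bound
\begin{equation}\label{alphah}
|\alpha-h|\les\delta^{3/2}\qquad\text{on }[t_0,t_e).
\end{equation}
To prove it, note that $|(\mc M(v)+\alpha^2)'|\les|\alpha'|\les\theta|v|_-^2$. Gronwall's inequality gives $\|v\|_2^2\les\delta^2e^{C\theta\sigma}$. Hence $|\alpha'|\les\|v\|_2^{3/2}\lambda^{1/2}\les\delta^{3/2}e^{-\sigma/4}$, and \eqref{alphah} follows.

By \eqref{alphah}, data with $h=\pm\delta$ lie in $\mc U_\pm$. By connectedness, every segment $\{w=\mathrm{const}\}$ meets $\mc N$.

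\subsection{Contraction}
\begin{proposition}\label{cone}
Let $\dot u$ solve the linearized equation along a solution with data \eqref{box}, and let $\sigma_1$ be a time before $t_e$.
\begin{enumerate}
\item If the full step $[\sigma_1,\sigma_1+\kappa_1]$ lies before $t_e$, then
\[
\nn(\sigma_1+\kappa_1)\le e^{-\kappa_1/4}\max\big(\nn(\sigma_1),M|\dot\alpha(\sigma_1)|\big).
\]
\item If $\nn(\sigma_1)\le M\dot\alpha(\sigma_1)$, then at all later times before $t_e$
\[
\nn\le2M\dot\alpha,\qquad\dot\alpha(\sigma)\ge\tfrac12e^{-(\sigma-\sigma_1)/10}\dot\alpha(\sigma_1).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Consider a step $I$ that starts at $\sigma_1$, and let $\eta$ be as in Lemma \ref{var}. By \eqref{v1}, the functions $\Phi$ of Lemma \ref{mod} satisfy $|\dot\Phi|\les\theta\lambda^{-1}\eta$. Varying \eqref{mt} and using \eqref{C}, we find
\begin{equation}\label{zeq}
\begin{aligned}
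z'&=\mc Bz+\big(0,\ 0,\ \dot\alpha+(\dot a-\dot\alpha-\dot\mu_b),\ 0,\ \dot m_\beta\big)+O(\theta\eta),\\
\dot\alpha'&=\lambda^{-1}\dot\Psi+O(\theta\eta).
\end{aligned}
\end{equation}
The pointwise bounds for $\dot a-\dot\alpha-\dot\mu_b$, $\dot m_\beta$, and $\lambda^{-1}\dot\Psi$ lose a factor $\lambda^{-1}$. To recover it, write
\[
\dot v=\dot\gamma v_s+p,\qquad p=(\dot v+\dot\gamma\mc J\e)-\dot\gamma(v_s+\mc J\e).
\]
By \eqref{v2} and \eqref{mono}, $\|p\|_{L^2_sX_-}\les\lambda^{-3/2}\eta$, so $\|p\|_{L^1_sX_-}\les\lambda^{-2}\eta$. On any subinterval of $I$,
\[
\int\dot\Phi\,ds=\big[\dot\gamma\Phi\big]-\int(\partial_s\dot\gamma)\Phi\,ds+\int d\Phi(v)p\,ds=O(\theta\lambda^{-1}\eta).
\]
Since $\lambda$ is monotone, it follows that $\int\dot\Phi\,d\sigma=O(\theta\eta)$. The same computation for $\Psi$ has an extra factor $q$ and gives $\int\lambda^{-1}\dot\Psi\,d\sigma=\int\dot\Psi\,ds=O(\theta\eta)$.

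We now solve \eqref{zeq} in integrated form and use \eqref{v3} for the remaining part of $\nn$. For small $\theta$ we first get $\eta\les\nn(\sigma_1)+|\dot\alpha(\sigma_1)|$. Then, for $\sigma\in I$,
\begin{gather*}
\nn(\sigma)\le\big(e^{-(\sigma-\sigma_1)/2}+C\theta^{1/2}\big)\nn(\sigma_1)+C|\dot\alpha(\sigma_1)|,\\
|\dot\alpha(\sigma)-\dot\alpha(\sigma_1)|\le C\theta\big(\nn(\sigma_1)+|\dot\alpha(\sigma_1)|\big).
\end{gather*}
Choose $M$ and then $\theta$ so that $C/M$ and $CM\theta^{1/2}$ are much smaller than $\kappa_1$. This gives (1). Under the hypothesis of (2) it also gives $\dot\alpha\ge e^{-\kappa_1/10}\dot\alpha(\sigma_1)$ and $\nn\le2M\dot\alpha$ on $I$. By (1) the hypothesis holds again at $\sigma_1+\kappa_1$, and (2) follows by iteration.
\end{proof}

\begin{lemma}\label{segment}
Let $u^\tau(t_0)$, $0\le\tau\le1$, be a segment in the box \eqref{box} with both ends in $\mc N$, and let $\dot u=\partial_\tau u^\tau$. There is no time $t_1<\inf_\tau t_e(u^\tau)$ at which $\nn<M\dot\alpha$ for all $\tau$.
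\end{lemma}
\begin{proof}
Suppose that such a time exists. The function $t_e$ is lower semicontinuous, so its infimum $t^*$ on the segment is attained. For $t_1\le t<t^*$, Proposition \ref{cone} gives $\partial_\tau\alpha>0$ and $|\partial_\tau\lambda^2|\les M\partial_\tau\alpha$.

Let $\bar\lambda=\max_\tau\lambda^\tau(t)$. By \eqref{onN}, $|\alpha^0|+|\alpha^1|\les\lambda_0^{1/2}\bar\lambda^2$. Therefore, for all $\tau$,
\[
|\alpha^\tau|\les\lambda_0^{1/2}\bar\lambda^2,\qquad|(\lambda^\tau)^2-\bar\lambda^2|\les M\lambda_0^{1/2}\bar\lambda^2 .
\]
Thus $\lambda^\tau\sim\bar\lambda$ and $|Y^\tau|\le\theta/2$. The solution that attains $t^*$ must then have $\lambda\to0$, so $\bar\lambda\to0$ as $t\to t^*$.

On the other hand, Proposition \ref{cone} gives $\partial_\tau\alpha\ge c(\lambda^\tau)^{1/5}$, with $c>0$ independent of $t$ and $\tau$. Integrating in $\tau$ we get $c\bar\lambda^{1/5}\les\alpha^1-\alpha^0\les\bar\lambda^2$, a contradiction.
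\end{proof}

\subsection{Regularity of the manifold}
At a fixed time before $t_e$, the functional $\dot\alpha$ and the seminorm $\nn$ depend continuously on $u(t_0)$, uniformly for $\|\dot u(t_0)\|_{H^2}\le1$. For the term $\mc M(D)=\|GD\|_2^2+\la G\mc KG^{-1}GD,GD\ra$ this uses the compactness of $\mc K$.

At $u(t_0)=S(t_0)$ the direction $e_*$ has $\dot\alpha=1$ and $\nn=0$ at time $t_0$. Hence, throughout the box, a direction $\dot w+\dot he_*$ satisfies $\nn<M\dot\alpha$ at $t_0$ whenever $\dot h>C_{\lambda_0}\|\dot w\|_{H^2}$. By Lemma \ref{segment}, no two points of $\mc N$ differ by such a vector. So $\mc N$ is the graph of a Lipschitz function $h=h(w)$. By connectedness, $\mc U_+$ and $\mc U_-$ are the regions above and below it.

To see that $h$ is $C^1$, fix a point of $\mc N$ with horizontal component $w$. Let $\dot\alpha_k(\cdot)$ and $\nn_k(\cdot)$ be the values of $\dot\alpha$ and $\nn$ along its trajectory at $\sigma=k\kappa_1$, as functions of $\dot u(t_0)$. Take pairs of distinct points of $\mc N$ that converge to the fixed point. Let $d_n$ be their differences, normalized in $H^2$. Lemma \ref{segment}, applied to both orientations of the segments, and the continuity noted above show that
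\[
\limsup_{n\to\infty}\big(M|\dot\alpha_k(d_n)|-\nn_k(d_n)\big)\le0\qquad\text{for each }k .
\]
By Proposition \ref{cone}(1) and induction, $\limsup_n\nn_k(d_n)\le C_{\lambda_0}e^{-k\kappa_1/4}$. The same bound then holds for $\limsup_n|\dot\alpha_k(d_n)|$. By Proposition \ref{cone}(2), $\dot\alpha_k(e_*)\gtrsim e^{-k\kappa_1/10}$. Consequently the bounded functionals $l_k=-\dot\alpha_k(\cdot)/\dot\alpha_k(e_*)$, restricted to horizontal vectors, satisfy
\[
\limsup_{w',w''\to w}\frac{|h(w')-h(w'')-l_k(w'-w'')|}{\|w'-w''\|_{H^2}}\le C_{\lambda_0}e^{-k\kappa_1/10}.
\]
It follows that $l_k$ is a Cauchy sequence and that $h$ is strictly differentiable at $w$, with derivative $\lim l_k$. A function that is strictly differentiable at every point is $C^1$.

\subsection{Scattering}
Let $u(t_0)\in\mc U_-$. A subscript $e$ denotes values at $t_e$. By \eqref{apriori} and \eqref{alphah},
\[
B_e=\sqrt{1-\theta}+O(\lambda_0^{1/2}),\qquad\theta\lambda_e^2\les\delta,\qquad\|R_e\|_{H^1}^2\les\lambda_0^{1/2}.
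\]
Let $\epsilon_0=|\log\lambda_0|^{-1/2}$. Consider the maximal interval after $t_e$ on which $\lambda\le\lambda_0$ and
\begin{equation}\label{boot}
|B|,|W|,|Y|\le2,\qquad q\le\theta\lambda,\qquad\int_{\sigma_e}^\sigma\zeta\le\epsilon_0 .
\end{equation}
There $\|v\|_2$ is small by \eqref{mass}. By \eqref{ode}, the quantities $B^2-Y-1$, $W$, and $Z$ are $O(\epsilon_0)$. By Lemma \ref{energy}, $q\les\epsilon_0^{1/2}\lambda$.

Subtract from $B$ the integral of the $O(\zeta)$ term in its equation. The result $\hat B=B+O(\epsilon_0)$ solves $\hat B'=\hat B^2-1+O(\epsilon_0)$. Since $\epsilon_0\ll\theta$, we have $|B|\le1.1$ throughout, and $B\le-\frac12$ after a $\sigma$-time $C_\theta$. This improves every bound in \eqref{boot} except the last. It also shows that $\lambda$ grows exponentially after the time $C_\theta$. Hence $|\xi-\xi_e|\les t-t_e\les_\theta\lambda$, and each dyadic range of $\lambda$ is covered by $O_\theta(1)$ windows of rate comparable to $\lambda$.

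By \eqref{R}, $|\partial_t[R]_{x,r}|\les r^{-2}$ on our interval. We use this with $r\sim\lambda(t)^{1/2}\sim2^{-n}$ and obtain
\[
\big|[R(t)]_{\xi(t),r}\big|\les_\theta1+\big|[R_e]_{\xi_e,2^{-n}}\big| .
\]
Now apply the first bound of Lemma \ref{log} on each window, and use $|a|\les\lambda^2$. With $2^{-n_0}\sim\lambda_0^{1/2}$, this gives
\[
\int_{\sigma_e}^\sigma\zeta\les_\theta\sum_{n\ge n_0}\frac{1+|[R_e]_{\xi_e,2^{-n}}|^2}{n^2}\les\frac1{n_0}+\|R_e\|_{H^1}^2 .
\]
The last inequality is the discrete Hardy inequality combined with \eqref{avg}. The result is $O_\theta(\epsilon_0^2)$, which improves the last bound in \eqref{boot}. So $\lambda$ reaches $\lambda_0$ at some time $t_1$.

At the last time when $\lambda=\delta^{1/3}$ we have $|\alpha|\le2\delta^{2/3}$. The remaining $\sigma$-time until $t_1$ is at most $|\log\delta|$. By \eqref{ode} and \eqref{mass}, $|\alpha'|\les\theta(\delta+|\alpha|)$. Hence $\|v(t_1)\|_2^2\les\delta^{2/3-C\theta}$, which tends to $0$ with $\delta$.

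At $t_1$ we have $b\in[-2\lambda_0,-\lambda_0/2]$. Up to scaling, phase, translation, and a Galilean boost, $G(t_1)Q$ is therefore the value of $S$ at the positive time $|b|$. Its forward evolution has $L^4_{t,x}$ norm $O(\lambda_0^{-1/4})$. By the $L^2$ stability lemma \cite{tvz}, finiteness of this norm persists under $L^2$ perturbations of the data whose size depends only on that norm and on the mass. For small $\delta$, therefore, $u$ is global and belongs to $L^4([t_1,\infty)\times\R^2)$. By the Strichartz estimates it scatters in $H^2$. This proves part (2) of Theorem \ref{main}.

\subsection{Log-log blow-up}
Let $u(t_0)\in\mc U_+$. After $t_e$ we redefine $d\sigma=b\,ds$ and $\zeta=|v|_-^2/b^2$, and we put $\Xi=\alpha/b^2$. At $t_e$ one has $\Xi=\theta(1+O(\theta))$ and $|\beta|/b+|\mc D|/b^2\les\lambda_0^{1/2}$. Consider the maximal interval on which
\begin{equation}\label{boot2}
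b>0,\qquad\theta/2\le\Xi\le2,\qquad|\beta|+q\le b .
\end{equation}
There $\alpha>0$, so \eqref{mass} gives $\theta b^2+\|v\|_2^2\les\delta$. By \eqref{ms} and Lemmas \ref{mod} and \ref{energy},
\begin{gather*}
(\log\lambda)'=-1+O(\zeta),\qquad(\log b)'=\Xi-1+O(\zeta),\qquad\Xi'=2\Xi(1-\Xi)+O(\zeta),\\
(\beta/b)'=-\Xi\,\beta/b+O(\zeta),\qquad(\mc D/b^2)'=-2\Xi\,\mc D/b^2+O(\zeta).
\end{gather*}

A $\sigma$-interval of length at most one is covered by $O(1)$ windows of rate comparable to $b$. By the second bound of Lemma \ref{log}, the integral of $\zeta$ over it is $O(1/|\log b|)$. This tends to $0$ uniformly as $\delta\to0$. The drift $2\Xi(1-\Xi)$ points inward near both ends of $[\theta/2,2]$, and the last two equations are damped at a rate of at least $\theta/2$. So, by Lemma \ref{energy}, the bounds \eqref{boot2} are strictly improved for small $\delta$. On bounded $\sigma$-intervals $\lambda$ and $b$ are bounded below, and the solution continues. Therefore \eqref{boot2} holds for all later $\sigma$.

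Finally,
\[
\big(\log(\lambda^2/b)\big)'=-1-\Xi+O(\zeta),\qquad\big(\log(\lambda/b)\big)'=-\Xi+O(\zeta).
\]
Since $dt=\lambda^2b^{-1}d\sigma$, the solution blows up at a finite time $T$, and $T-t\les\lambda^2/b$. Also $\|\nabla u\|_2\sim\lambda^{-1}$, so
\[
(T-t)\|\nabla u(t)\|_2\les\lambda/b\to0 .
\]
By \eqref{alpha} and \eqref{mass}, $0<\|u\|_2^2-\|Q\|_2^2\les\delta$. Theorem \ref{dich} now gives \eqref{loglog}, and Theorem \ref{main} is proved.\qed

\section{Linear Estimates}\label{linear}
\subsection{Spectrum of the Hamiltonian}
The group $e^{t\mc L}$ preserves $P_cH^1$ and the form $\la Lh,h\ra$. By \eqref{weinstein}, $\mc L$ is skew-adjoint on $P_cH^1$ for this inner product, so its spectrum is imaginary. A solution of $\mc Lh=i\omega h$ in the complexified space, with $\omega>0$, yields a nontrivial real solution of
\begin{equation}\label{eig}
L_+h_1=\omega h_2,\qquad L_-h_2=\omega h_1 .
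\end{equation}

The next lemma is not new in substance. Li \cite{li} determined the spectrum of $\mc L$ from the spectral property, and Kim \cite{kim} excluded non-threshold embedded eigenvalues without it. We include the short virial argument.

\begin{lemma}\label{spec}
Let $h_1,h_2$ solve \eqref{eig}. Suppose that $\omega>0$ and $h_j\in H^1$, or that $\omega=1$ and $h_j\in L^\infty$. Then $h_1=h_2=0$.
\end{lemma}
\begin{proof}
In the second case $(-\Delta+2)(h_1-h_2)$ and $\Delta(h_1+h_2)$ decay exponentially. Hence $h_1-h_2$ decays exponentially and $\nabla h_j=O(|y|^{-2})$.

We pair \eqref{eig} with $Q$, $\Lambda Q$, $\nabla Q$, and $yQ$, using $L_-Q=L_+\nabla Q=0$, $L_+\Lambda Q=-2Q$, and $L_-(yQ)=-2\nabla Q$. This gives $h_1\perp Q,yQ$ and $h_2\perp\Lambda Q,\nabla Q$. Choose $k_1\in h_1+\R\Lambda Q$ and $k_2\in h_2+\R Q$ such that also $k_1\perp\Lambda Q$ and $k_2\perp\Lambda^2Q$. Then all the orthogonality conditions of Assumption \ref{SP} hold, and
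\[
L_+k_1-\omega k_2\in\R Q,\qquad L_-k_2-\omega k_1\in\R\Lambda Q .
\]

Multiply these relations by $\Lambda k_1$ and $\Lambda k_2$, add, and integrate over $|y|<r$. The right-hand sides contribute nothing as $r\to\infty$. With $k=(k_1,k_2)$, the boundary terms are bounded by a multiple of
\[
\int_{|y|=r}\big(r|\nabla k|^2+|k||\nabla k|+r|k_1^2+k_2^2-2\omega k_1k_2|\big),
\]
which tends to $0$ along a sequence of radii in both cases. What remains says that the quadratic form of Assumption \ref{SP} vanishes at $k$. By logarithmic cutoffs, the assumption extends to bounded functions with gradient in $L^2$. So $k$ is constant, and $k=0$ by orthogonality. Thus $h_1+ih_2$ lies in the generalized kernel, and it vanishes because $\omega\ne0$.
\end{proof}

Erdo\u gan, Green \cite{eg} consider the operators
\[
\begin{pmatrix}-\Delta+1-V_1&-V_2\\V_2&\Delta-1+V_1\end{pmatrix}
\]
in $\R^2$. They assume that the potentials decay sufficiently fast, that $\left(\begin{smallmatrix}V_1&V_2\\V_2&V_1\end{smallmatrix}\right)$ is positive, and that $-\Delta+1-V_1+V_2\ge0$. They also assume that there are no embedded eigenvalues and that the thresholds are regular, which amounts to the absence of nonzero bounded solutions at $\pm1$. Under these conditions they prove dispersive estimates on the continuous spectral subspace. By Lemma \ref{spec} their theorem applies with $V_1=2Q^2$, $V_2=Q^2$. It states that $\|e^{t\mc L}P_c\|_{1\to\infty}\les|t|^{-1}$ and, with $w=\log^2(2+|y|)$,
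\begin{equation}\label{EG}
\|w^{-1}e^{t\mc L}P_ch\|_\infty\les\frac{\|wh\|_1}{|t|\log^2|t|}\qquad\text{for }|t|>2 .
\end{equation}

\subsection{The complex structure}
\begin{proof}[Proof of Proposition \ref{J}]
For real $\tau$, the form $\la Lh,g\ra-\tau\la ih,g\ra$ is coercive on $P_cH^1$, uniformly in $\tau$. By the Lax--Milgram theorem, $\mc R(\tau)=(\tau-\mc L)^{-1}P_c$ is bounded from $L^2$ to $H^1$, uniformly in $\tau$. In particular $\mc L$ is invertible on $P_cH^1$.

Define $\mc J$ on $P_cH^1$ by the polar decomposition $\mc L=-\mc J|\mc L|$, and let $\mc J=0$ on the generalized kernel. Then $\mc J$ commutes with $\mc L$ and $\mc J^2=-P_c$. The spectral theorem gives $\mc J=-\frac1\pi\,\mathrm{p.v.}\!\int\mc R(\tau)\,d\tau$.

Let $\mc R_0(\tau)=(\tau+i(1-\Delta))^{-1}$, for which the same integral equals $i$. Two applications of the resolvent identity give
\[
\mc J-i=-iP_0-\frac1\pi\int\mc R_0\,\big(iVP_c+iV\mc R\,iV\big)\,\mc R_0\,d\tau .
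\]
The middle factor maps $\la y\ra^NL^2$ to $\la y\ra^{-N}L^2$, uniformly in $\tau$. With any polynomial weight, the multiplier $\mc R_0$ has norm $O(\la\tau\ra^{-1})$ on $L^2$ and $O(\la\tau\ra^{-1/2})$ from $L^2$ to $H^1$. The same is true of the adjoints. Hence $\mc K=-i(\mc J-i)$ is localizing.

For $g,h\in P_cH^1$ one has $\mc M(g,h)=\la\mc Jg,ih\ra=\la L|\mc L|^{-1}g,h\ra$. In general $\mc M(g,h)=\mc M(P_cg,P_ch)$. So $\mc M$ is symmetric and nonnegative, and $\mc L$, $\mc J$ are skew-symmetric for it. Finally, $\mc K$ is compact on $L^2$ and $\ker(1+\mc K)=\ker\mc J$ is the generalized kernel. Therefore $\mc M$ is coercive on $P_cL^2$.
\end{proof}

\subsection{The Strichartz estimate}
As in \cite{bec}, the usual $TT^*$ argument is obstructed by the lack of selfadjointness. Here we avoid the obstruction by taking adjoints with respect to $\mc M$.

\begin{proof}[Proof of Proposition \ref{str}]
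The relevant evolution is
\[
U(t)=e^{t(\mc L+\mc J)}P_c=e^{t\mc L}P_c(\cos t+\sin t\,\mc J).
\]
It preserves $\mc M$, so it is bounded on $L^2$. By \eqref{EG}, $\|U(t)\|_{X_+\to X_-}$ is integrable in $t$. By interpolation, $\|U(t)\|_{6/5\to6}\les|t|^{-2/3}$. We have
\[
\mc M\Big(\int U(-t)F(t)\,dt\Big)=\iint\la\mc JU(t'-t)F(t),iF(t')\ra\,dt\,dt' .
\]
The Young and Hardy--Littlewood--Sobolev inequalities now give $\|\int U(-t)F\,dt\|_2\les\|F\|_{\mc F}$. Since $\la U(t)h,iF\ra=\la h,iU(-t)F\ra$, duality gives $\|U(t)h\|_{L^2X_-}\les\|h\|_2$.

It remains to bound the Duhamel integral in $L^2X_-$. For $F\in L^2X_+$ we use Young's inequality, and for $F\in L^1L^2$ Minkowski's. For $F\in L^{3/2}L^{6/5}$ we compose the two bounds just proved and apply the Christ--Kiselev lemma \cite{ck}, which is allowed because $3/2<2$.
\end{proof}

\subsection{Estimates at zero energy}
Let $\Gamma=-\frac1{2\pi}\log|y|$.

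\begin{lemma}\label{liouville}
Let $h\in X_-$ satisfy $P_0h=0$, $\nabla h\in L^2+L^4$, $(\Delta+\mc V)h=0$, and $\int\mc Vh=0$. Then $h=0$.
\end{lemma}
\begin{proof}
By Liouville's theorem, $h-\Gamma*\mc Vh$ is constant. Since $\mc Vh$ decays rapidly and has mean zero, $h$ is bounded. The equation says that $\mc Lh=-\mc Jh$. The identities of Proposition \ref{J} extend to polynomially weighted spaces, so $\mc L^2h=-h$. By elliptic regularity $\mc Lh$ is bounded. Writing $h=h_1+ih_2$, the pairs $(h_1,L_+h_1)$ and $(L_-h_2,h_2)$ are bounded solutions of \eqref{eig} with $\omega=1$. They vanish by Lemma \ref{spec}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
It suffices to prove \eqref{coer} when $P_0h=0$. By Weyl's theorem and Lemma \ref{spec}, $|\mc L|\ge1$ on $P_cH^1$. Hence $\mc E(h)=\la Lh,h\ra-\mc M(h)\ge0$ on this space. Suppose that $h_n\in P_cH^1$, $\|h_n\|_E=1$, and $\mc E(h_n)\to0$. A subsequence converges in $X_-$ to some $h$ with $\nabla h\in L^2$ and $P_0h=0$.

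By the Cauchy--Schwarz inequality for $\mc E$, we have $\mc E(h_n,g)=\mc E(h_n,P_cg)\to0$ for every test function $g$. So $(\Delta+\mc V)h=0$. Testing against a dilated cutoff and using $\nabla h\in L^2$ gives $\int\mc Vh=0$. By Lemma \ref{liouville}, $h=0$. But then $\|h_n\|_E\to0$, a contradiction.

The forms $\mc H_1$ and $\mc H_2$ are bounded on $X_-$ after an integration by parts. For rapidly decaying $h\in P_cH^1$ one has $\la h,\Lambda h\ra=0$, so $\mc H_2(h)=\la\mc Jh,i\Lambda h\ra$. Since $i\Lambda$ is symmetric and $\mc J^2h=-h$, this changes sign when $h$ is replaced by $\mc Jh$. The general case follows by density.

We turn to \eqref{flux}. Let $g=(\Delta+\mc V)h$ and $k=\nabla h-\nabla\Gamma*\mc Vh$. At frequency $\varsigma$ one has both
\[
|\hat k|=|\varsigma|^{-1}|\hat g|\qquad\text{and}\qquad|\hat k|\les|\widehat{\nabla h}|+|\varsigma|^{-1}|h|_- .
\]
Use the first relation for $|\varsigma|>N$ and the second for $|\varsigma|\le N$. The Hausdorff--Young inequality gives $\|k\|_4\les N^{-1/2}\|g\|_2+N^{1/2}\|h\|_E$. Optimizing in $N$,
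\begin{equation}\label{k}
\|k\|_4^2\les\|g\|_2\|h\|_E .
\end{equation}

The symmetrization of the kernel $y\cdot(y-y')/|y-y'|^2$ is the constant $\frac12$. Substituting $\nabla h=\nabla\Gamma*\mc Vh+k$ in the definition of $\mc H_1$, we therefore obtain the Pohozaev identity
\begin{equation}\label{poh}
\mc H_1(h)=\frac1{4\pi}\Big|\int\mc Vh\Big|^2+O(|h|_-\|k\|_4).
\end{equation}

Finally we claim that
\begin{equation}\label{charge}
|h|_-\les\Big|\int\mc Vh\Big|+\|k\|_4+|P_0h|_- .
\end{equation}
Otherwise there are $h_n$ with $|h_n|_-=1$ for which the right-hand side tends to $0$. By the Hardy--Littlewood--Sobolev inequality, $\nabla h_n$ is bounded in $L^4$. By Morrey's inequality, a subsequence converges in $X_-$. The limit has norm $1$ and satisfies the hypotheses of Lemma \ref{liouville}, which is impossible. Combining \eqref{k}, \eqref{poh}, and \eqref{charge} proves \eqref{flux}.
\end{proof}

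\end{document}
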